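\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathds{1}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bo}{\mathbf{1}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\ed}{\mathfrak{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[The Electrostatics of Conductors]{The Electrostatics of Conductors in Many-Body Quantum Mechanics}
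\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the classical electrostatics of conductors from the Schr\"odinger equation for electrons and nuclei. Adding a particle of charge $e$ to a smooth body of size $L$, capacity $\sC$ and net charge $Q=O(L^2)$ changes its free energy by $eQ/\sC$, up to an error bounded independently of $L$. In the whole range $L\ll|Q|\ll L^3$, the charging energy is $Q^2/2\sC$ and the microscopic potential is that of a perfect conductor, to leading order. The theorems of Lieb--Lebowitz and Graf--Schenker identify this energy only when $|Q|$ is of order $L^2$. Our estimates hold in the canonical ensemble, down to zero temperature, and for several bodies of Lipschitz shape.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A charged piece of matter in equilibrium is described in classical physics by three rules. The potential is constant inside it, the excess charge sits on its surface, and the work needed to give it the charge $Q$ is
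\begin{equation}
F(Q)-F(0)\approx\frac{Q^2}{2\sC}.
\label{eq:law}
\end{equation}
Here $\sC$ is the \emph{capacity} of the body. It depends on the shape, is proportional to the linear size $L$, and does not depend on the material. The ratio $V=Q/\sC$ is the \emph{voltage}. In a microscopic theory, $F(Q)$ is the free energy of about $L^3$ quantum electrons and nuclei with Coulomb forces, and~\eqref{eq:law} has to be proved.

The first result is due to Lieb and Lebowitz~\cite{LieLeb-72}. They showed that, in an ellipsoid, a net charge of order $L^2$ adds the term $Q^2/2\sC$ to the thermodynamic limit. Graf and Schenker~\cite{GraSch-95} treated more general shapes. See~\cite{LieNar-75,Lewin-22} for Jellium and Riesz gases, and~\cite{PenSmi-72} for classical systems in an external field. These are theorems about the free energy per unit volume, so they give~\eqref{eq:law} with a remainder $o(L^3)$. They determine the charging energy only when the voltage grows like the size of the body. When $|Q|\ll L^2$, both sides of~\eqref{eq:law} disappear in the remainder. For a sphere of one centimeter at one kilovolt, the right side is about $10^{-14}L^3$ in atomic units. To our knowledge, the validity of~\eqref{eq:law} for such smaller charges has remained open.

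We settle this question here. For a smooth body which is initially neutral, and which is charged by adding or removing electrons, we prove that
\begin{equation}
\left|F(Q)-F(0)-\frac{Q^2}{2\sC}\right|\leq C|Q|\left(1+\frac{Q^2}{L^4}\right),
\label{eq:main_intro}
\end{equation}
as long as the number of electrons stays of order $L^3$. The relative error is $O(L/|Q|+|Q|/L^3)$. Hence~\eqref{eq:law} holds whenever
$$L\ll|Q|\ll L^3.$$
The first condition only asks that the voltage be large compared with a constant independent of the size. At lower voltages the work function of the material competes with the capacity term. In the regime $|Q|\sim L^2$ of~\cite{LieLeb-72,GraSch-95}, our remainder is $O(L^2)$ instead of $o(L^3)$. We also prove the other two rules, and we allow several insulated bodies, in which case $\sC$ becomes Maxwell's capacitance matrix. We have not computed the constant $C$.

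The inequality~\eqref{eq:main_intro} is obtained one particle at a time. This requires a bound on the electrostatic potential which is uniform in $L$ and valid up to the surface. The existing proofs of the thermodynamic limit~\cite{LieLeb-72,Fefferman-85,HaiLewSol-09} do not provide one. Uniform bounds are known in Thomas--Fermi--von Weizs\"acker theory~\cite{CatLeBLio-98,NazOrt-17}. For the classical one-component plasma there are the local laws of~\cite{ArmSer-21}, and the estimates of~\cite{Thoma-25,CohHer-25}, where the potential is controlled by resampling one particle. For quantum electrons around clamped nuclei, local screening estimates appear in the recent proof of the ionization conjecture~\cite{OpenAI-26}. That work starts from a state which minimizes the energy over all particle numbers. Here the particle numbers are prescribed, and the voltage is not known in advance.

\medskip

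Section~\ref{sec:results} introduces the model and states our two theorems. In Section~\ref{sec:a_priori} we prove a weighted form of the stability of matter and estimate the cost of moving one particle. The theorems are proved in Section~\ref{sec:proof}.

\section{Main results}\label{sec:results}

\subsection{The canonical free energy}

Let $D_1,\dots,D_K\subset\R^3$ be non-empty bounded open sets with Lipschitz boundaries and disjoint closures. The $k$th body occupies the container $\Omega_k=LD_k$, and we put $\Omega=\bigcup_k\Omega_k$.

There are finitely many species of particles. The species $\alpha$ has a mass $m_\alpha>0$, a charge $e_\alpha\neq0$ and a finite number of spin states, and it is confined to the container $\Omega_{k(\alpha)}$. Electrons in different containers count as different species, so the bodies are insulated from each other. We assume that \emph{every container has species of both signs, and all negative species are fermions}. Positive species may be bosons or fermions.

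For particle numbers $\bN=(N_\alpha)$ with sum $N$, the Hilbert space $\gH_\bN$ is the tensor product of the symmetric or antisymmetric $N_\alpha$-particle spaces over $\Omega_{k(\alpha)}$. We write $j\in\alpha$ when particle $j$ is of species $\alpha$, and then $m_j=m_\alpha$, $e_j=e_\alpha$, $k(j)=k(\alpha)$. The Hamiltonian is
$$H=\sum_{j=1}^N\frac{-\Delta_j}{2m_j}+\sum_{1\leq i<j\leq N}\frac{e_ie_j}{|x_i-x_j|},$$
with Dirichlet boundary conditions. Wave functions are extended by zero. The free energy at temperature $T>0$ is
\begin{equation}
\boxed{F(\bN):=-T\log\tr_{\gH_\bN}e^{-H/T}}
\end{equation}
and $\av{\,\cdot\,}$ is the expectation in the Gibbs state. At $T=0$ both are defined as limits, so that $F(\bN)$ is the ground state energy. The net charges, the charge distribution and the microscopic potential are
$$Q_k=\sum_{k(\alpha)=k}e_\alpha N_\alpha,\qquad q=\sum_{j=1}^Ne_j\delta_{x_j},\qquad\Phi=q\ast\frac1{|x|}.$$
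We denote by $n(x)$ the number of particles in the ball $B(x,2)$, and by $\bN\pm\bo_\alpha$ the particle numbers with one more or one fewer particle of species $\alpha$.

\subsection{Classical conductors}

Let $h_k$ minimize $\int|\nabla h|^2$ among the functions $h\in\dot H^1(\R^3)$ which equal $\delta_{kl}$ on $\Omega_l$ for every $l$. It is harmonic outside $\overline\Omega$, tends to zero at infinity, and satisfies $0\leq h_k\leq1$. By the usual cone barriers, there is $\gamma\in(0,1]$, depending only on the sets $D_k$, such that
\begin{equation}
|h_k(x)-\delta_{kl}|\leq C\left(\frac{\dist(x,\Omega_l)}L\right)^\gamma\qquad\text{for all $x\in\R^3$.}
\label{eq:Holder}
\end{equation}
For $C^{1,1}$ boundaries one can take $\gamma=1$. The \emph{capacitance matrix}
$$\sC_{kl}=\frac1{4\pi}\int_{\R^3}\nabla h_k\cdot\nabla h_l$$
equals $L$ times a fixed positive definite matrix. Perfect conductors with the charges $Q=(Q_k)$ have the voltages, potential and energy
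\begin{equation}
\boxed{V=\sC^{-1}Q,\qquad h_V=\sum_kV_kh_k,\qquad W(Q)=\frac12\,Q\cdot\sC^{-1}Q.}
\end{equation}

\subsection{The charging energy and the potential}

We fix $A\geq1$, assume $0\leq T\leq A$, and call $\bN$ \emph{admissible} when
$$A^{-1}L^3\leq N_\alpha\leq AL^3\qquad\text{for all $\alpha$.}$$
The constants $C,c>0$ below depend only on $A$, $\gamma$, the sets $D_k$ and the list of species. Our errors are measured by
$$\cR(Q):=1+\frac{|Q|}{L^{1+\gamma}}+\frac{|Q|^2}{L^4}.$$
This is bounded for smooth bodies with $|Q|=O(L^2)$. For every shape, it is much smaller than $|V|$ when $L\ll|Q|\ll L^3$.

\begin{theorem}[Charging energy]\label{thm:energy}
For $L\geq C$, every admissible $\bN$ and every species $\alpha$, we have
\begin{equation}
\boxed{\big|F(\bN+\bo_\alpha)-F(\bN)-e_\alpha V_{k(\alpha)}\big|\leq C\,\cR(Q).}
\label{eq:one_step}
\end{equation}
If $\bN'$ is also admissible and has the charges $Q'$, then
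\begin{equation}
\big|F(\bN)-F(\bN')-W(Q)+W(Q')\big|\leq C\big(\cR(Q)+\cR(Q')\big)\,|\bN-\bN'|.
\label{eq:Lipschitz}
\end{equation}
\end{theorem}

The estimate~\eqref{eq:main_intro} is the case $K=1$, $\gamma=1$, $Q'=0$ of~\eqref{eq:Lipschitz}. The second theorem describes the state itself.

\begin{theorem}[Electrostatic potential]\label{thm:potential}
For $L\geq C$, every admissible $\bN$ and every $x\in\R^3$, we have
\begin{equation}
\av{\int_{B(x,1)}|\Phi-h_V|^2}+\av{n(x)^{5/3}}\leq C\,\cR(Q)^2.
\label{eq:potential}
\end{equation}
\end{theorem}

The point $x$ may be inside a body, on its surface, or outside. In particular, the potential in an empty cavity of a body is constant up to $O(\cR(Q))$ in mean square, which is the Faraday cage effect.

The classical charge distribution $q_V=-\Delta h_V/4\pi$ is carried by $\partial\Omega$. For $\zeta\in C_c^\infty(\R^3)$, two integrations by parts and~\eqref{eq:potential} give
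$$\av{\Big|\int\zeta(x/L)\,d(q-q_V)(x)\Big|^2}^{1/2}\leq C_\zeta\,L\,\cR(Q).$$
The right side is $o(|Q|)$ when $L\ll|Q|\ll L^3$. On the macroscopic scale, the excess charge is therefore distributed over the surface according to $q_V$.

We can also compare with bodies which are taken apart. Let $F_k$ be the free energy of the $k$th body alone.

\begin{corollary}[Interaction of charged bodies]\label{cor:force}
Let $L\geq C$, let $\bN$ and $\bN^0$ be admissible, and assume that every body is neutral for $\bN^0$. Then
\begin{equation}
\Big|F(\bN)-\sum_kF_k(\bN^0)-W(Q)\Big|\leq CL+C\,\cR(Q)\,|\bN-\bN^0|.
\label{eq:force}
\end{equation}
\end{corollary}

The numbers $F_k(\bN^0)$ do not depend on the positions of the bodies. Suppose that $|\bN-\bN^0|=O(|Q|)$ and $L\ll|Q|\ll L^3$. Then the work needed to displace the bodies at fixed charges is the change in $W(Q)$, up to $o(|Q|^2/L)$.

\begin{remark}[Size of the error]\rm
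The term $1$ in $\cR(Q)$ cannot be replaced by $o(1)$. Otherwise the free energy per unit volume of neutral matter would not depend on the density, whereas it diverges at high density by the Pauli principle. We do not claim that the other two terms are optimal.
\end{remark}

\begin{remark}[Metals and insulators]\rm
Our results concern equilibrium and say nothing about the time needed to reach it. They do not distinguish metals from insulators, because band gaps and contact potentials are of the size of the error in~\eqref{eq:one_step}. Note also that the conductor is the container, even when the matter condenses in a part of it.
\end{remark}

\begin{remark}[What is not proved]\rm
The proof moves particles of both signs, so it does not cover clamped nuclei. We do not identify the bounded term in~\eqref{eq:one_step}. We also do not reach the scale $|Q|\sim L^{1/2}$ of the thermal charge fluctuations studied in~\cite{Jancovici-03}.
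\end{remark}

\section{A priori estimates}\label{sec:a_priori}

All our constants are uniform in $T\in(0,A]$. For fixed $L$ and $\bN$, the observables in~\eqref{eq:potential} are bounded, so the case $T=0$ follows by taking a limit. From now on $T>0$, $L$ is large and $\bN$ is admissible.

Let $(\Psi_n)$ be an orthonormal eigenbasis of $H$ on $\gH_\bN$, with eigenvalues $E_n$ and Gibbs weights $p_n=e^{(F(\bN)-E_n)/T}$. For a function $w\geq0$ on $\R^3$ we write $w_j=w(x_j)$ and
$$\cN_w=\sum_jw_j,\qquad\cT_w=-\sum_j\frac{\nabla_j\cdot w_j\nabla_j}{2m_j}.$$
The potential seen by particle $j$ is $\Phi_j=\sum_{i\neq j}e_i/|x_i-x_j|$, and we put
$$\cE_j:=\frac{-\Delta_j}{4m_j}+e_j\Phi_j.$$
Only half of the kinetic energy is included in $\cE_j$. The other half will be used to control the entropy. Operator inequalities are meant in the sense of quadratic forms.

\subsection{Known inequalities}

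The Lieb--Thirring inequality~\cite{LieThi-75} states that
\begin{equation}
\tr(-\Delta)\Gamma\geq c\int_{\R^3}\rho_\Gamma^{5/3}
\label{eq:LT}
\end{equation}
for every one-particle operator $0\leq\Gamma\leq1$ with density $\rho_\Gamma$, where $c$ depends on the number of spin states. If $\alpha$ is a fermionic species and $n_\square$ counts its particles in a unit cube $\square$, we also have
\begin{equation}
\sum_{j\in\alpha}\int\1_\square(x_j)|\nabla_j\Psi|^2\geq\int\big(c\,n_\square^{5/3}-C\big)|\Psi|^2.
\label{eq:exclusion}
\end{equation}
As in~\cite{DysLen-67}, this is seen by fixing which particles lie in $\square$ and adding up the lowest Neumann eigenvalues of the cube.

For any real Lipschitz function $\xi$ of the positions, the eigenvalue equation gives
\begin{equation}
\av{\xi\Psi_n,(H-E_n)\xi\Psi_n}=\sum_i\frac1{2m_i}\int|\nabla_i\xi|^2|\Psi_n|^2.
\label{eq:multiplier}
\end{equation}
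The function $\xi$ need not be symmetric, since $\Psi_n$ is also an eigenfunction of $H$ on the space without symmetry conditions.

Finally, we need a version of the energy-entropy balance inequality~\cite{Roepstorff-76,AraSew-77}.

\begin{lemma}[Energy-entropy balance]\label{lem:EEB}
Let $B_\iota:\gH_\bN\to\gH_{\bN'}$ be a measurable family of bounded operators which preserve the form domain of $H$, and let $\lambda_\iota\geq0$. Then
\begin{multline*}
\int d\iota\sum_np_n\av{B_\iota\Psi_n,\big(H-E_n+F(\bN)-F(\bN')+T\lambda_\iota\big)B_\iota\Psi_n}\\
\geq-T\int e^{-\lambda_\iota}\av{B_\iota B_\iota^*}'d\iota,
\end{multline*}
where $\av{\,\cdot\,}'$ is the Gibbs expectation on $\gH_{\bN'}$.
\end{lemma}

\begin{proof}
Let $\Psi'_m$, $E'_m$, $p'_m$ be the eigenvectors, eigenvalues and Gibbs weights on $\gH_{\bN'}$. Apply $u\geq-e^{-u}$ to $u=\log(p_n/p'_m)+\lambda_\iota$. This gives
$$p_n\big(E'_m-E_n+F(\bN)-F(\bN')+T\lambda_\iota\big)\geq-Te^{-\lambda_\iota}p'_m.$$
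Multiply by $|\langle\Psi'_m,B_\iota\Psi_n\rangle|^2$, sum over $m,n$ and integrate over $\iota$.
\end{proof}

\subsection{Stability of matter with a weight}

We split the Coulomb potential as
$$\frac1{|x|}=Y(x)+v(x),\qquad Y(x)=\frac{e^{-|x|}}{|x|}.$$
Then $(1-\Delta)Y=4\pi\delta_0$, $-\Delta v=Y$ and $v(0)=1$. Stability for the Yukawa potential is known~\cite{ConLieYau-88}. We need it with slowly varying charges. Our proof goes through an inequality of Baxter's type~\cite{Baxter-80}, which we obtain from the decomposition into balls of~\cite{FefLla-86,HaiSei-02}.

\begin{lemma}[Weighted stability]\label{lem:stability}
Let $w>0$ be a bounded Lipschitz function on $\R^3$ with $|\nabla w|\leq w/2$. Then
\begin{equation}
\sum_{i\neq j}\sqrt{w_iw_j}\,e_ie_jY(x_i-x_j)\geq-\frac18\cT_w-C\cN_w.
\label{eq:stability}
\end{equation}
\end{lemma}

\begin{proof}
We have
$$Y(x-x')=\int_0^\infty g(R)\int_{\R^3}\1_{B(z,R)}(x)\1_{B(z,R)}(x')\,dz\,dR$$
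with
$$g(r/2)=\frac4\pi e^{-r}\big(r^{-2}+4r^{-3}+8r^{-4}+8r^{-5}\big).$$
Indeed, as a function of $r=|x-x'|$, the inner integral has the second derivative $\frac\pi2r\1(r<2R)$, and $Y''(r)/r=\frac\pi2\int_{r/2}^\infty g$. Note that $0\leq g(R)\leq CR^{-5}e^{-3R/2}$.

Put $a_j=e_j\sqrt{w_j}$ and consider one ball $B(z,R)$. If all the particles in it have the same sign, their contribution $\sum_{i\neq j}a_ia_j$ is non-negative. Otherwise, let $a$ be the largest $|a_j|$ in the ball. Let $S_\pm$ be the sum of $|a_j|$ over its positive and negative particles, and let $n_-\geq1$ be the number of the latter. Then
$$\sum_{i\neq j}a_ia_j\geq(S_+-S_-)^2-a(S_+-S_-)-2aS_-\geq-3a^2n_-.$$
Moreover $a^2\leq Ce^Rw_i$ for every particle $i$ in the ball. Let $d(x)$ be the distance from $x$ to the nearest positive particle. A ball containing both $x_i$ and a positive particle has $R\geq d(x_i)/2$. Hence the left side of~\eqref{eq:stability} is at least
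$$-C\sum_{e_i<0}w_i\int_{d(x_i)/2}^\infty\frac{dR}{R^2}\geq-C\sum_{e_i<0}\frac{w_i}{d(x_i)}.$$

Fix a negative species and freeze the positions and spins of all the others. The resulting normalized wave function has a one-particle density matrix $0\leq\Gamma\leq1$, with density $\rho$. Apply~\eqref{eq:LT} to $\zeta_z\Gamma\zeta_z$, where $0\leq\zeta_z\leq1$ is a smooth cut-off equal to one on the unit cube centered at $z\in\mathbb Z^3$. Multiplying by $w(z)$ and summing gives
$$\int w\rho^{5/3}\leq C\tr(-\nabla\cdot w\nabla)\Gamma+C\int w\rho.$$
For every $\tau>0$ we have
$$\frac\rho d\leq\rho+\tau\rho^{5/3}+\tau^{-3/2}\,\frac{\1(d<1)}{d^{5/2}},\qquad\int_{d<1}\frac w{d^{5/2}}\leq C\sum_{e_j>0}w_j.$$
Choosing $\tau$ small and integrating over the frozen variables proves~\eqref{eq:stability}.
\end{proof}

\subsection{Adding a particle}

We want to add a particle at a given point $y$ to an arbitrary state. We place it in a ball around $y$ which contains no other particle. Then its statistics plays no role, and Newton's theorem gives its interaction energy exactly. The radius of the ball has to depend on the configuration, through
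$$\delta(y):=\min\big(1,|y-x_1|,\dots,|y-x_N|\big).$$
To make this choice smooth, we average over all radii with the smooth layer cake method of~\cite[Proof of Thm.~3]{LewLieSei-20}, applied to $\delta(y)$ in place of a density.

Fix $\theta\in C_c^\infty(\R)$, supported in $(1/8,1/2)$, with $0\leq\theta\leq1$ and $\int_0^\infty\theta(r)^2\,dr/r=1$. Fix a normalized radial function $u\in C_c^\infty(B(0,1))$ and put $u_{y,r}(x)=r^{-3/2}u((x-y)/r)$, in a fixed spin state. With $a_\alpha^*$ the creation operator of the species $\alpha$, we define
\begin{equation}
\boxed{I_{y,r}:=a_\alpha^*(u_{y,r})\;\theta\!\left(\frac r{\delta(y)}\right).}
\end{equation}
A bounded probability density $\omega$ is called \emph{allowed for $\alpha$} if $B(y,1)\subset\Omega_{k(\alpha)}$ for all $y$ in its support. For such an $\omega$ we write
$$\Phi[\omega]=\int\omega\,\Phi,\qquad\Theta[\omega]=\int\frac{\omega(y)}{\delta(y)^2}\,dy\geq1,\qquad d\mu=\omega(y)\,dy\,\frac{dr}r.$$

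\begin{lemma}[Insertion]\label{lem:insertion}
Let $\omega$ be allowed for $\alpha$. Then $\int I_{y,r}^*I_{y,r}\,d\mu=1$ and
\begin{equation}
\int I_{y,r}^*HI_{y,r}\,d\mu\leq H+e_\alpha\Phi[\omega]+C\Theta[\omega].
\label{eq:insertion_energy}
\end{equation}
If $b=b_0+\cN_w$ with a constant $b_0\geq0$ and a bounded function $w\geq0$, then
\begin{equation}
\int I_{y,r}\,b\,I_{y,r}^*\,d\mu\leq b.
\label{eq:insertion_entropy}
\end{equation}
\end{lemma}

\begin{proof}
Write $\theta_r=\theta(r/\delta(y))$. This is a symmetric Lipschitz function of the positions, which vanishes unless $B(y,2r)$ contains no particle. The terms in the (anti)symmetrization of $u_{y,r}\otimes\theta_r\Psi$ therefore have disjoint supports. Hence $\|I_{y,r}\Psi\|=\|\theta_r\Psi\|$, and Newton's theorem gives
$$\av{I_{y,r}\Psi,HI_{y,r}\Psi}=\av{\theta_r\Psi,\left(H+e_\alpha\Phi(y)+\frac{\|\nabla u\|^2}{2m_\alpha r^2}\right)\theta_r\Psi}.$$
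We have $\int\theta_r^2\,dr/r=1$. Since $\sum_i|\nabla_i\delta(y)|^2\leq1$ almost everywhere, we also have
$$\int_0^\infty\Big(\frac{\theta_r^2}{r^2}+\sum_i|\nabla_i\theta_r|^2\Big)\frac{dr}r\leq\frac C{\delta(y)^2}.$$
The first two claims now follow from the IMS localization formula.

Let $\delta^{(j)}$ be the function $\delta$ computed without particle $j$. We use the Cauchy--Schwarz inequality in the variable of the annihilated particle, and the fact that $b$ increases when a particle is added. This yields
$$\av{I_{y,r}^*\Psi,b\,I_{y,r}^*\Psi}\leq\sum_{j\in\alpha}\int\1(|x_j-y|<r)\;\theta\!\left(\frac r{\delta^{(j)}(y)}\right)^2b\,|\Psi|^2.$$
The $j$th integrand vanishes unless $x_j$ is strictly closer to $y$ than all the other particles. For a given configuration, this selects at most one $j$, independently of $r$. Integrating over $r$ and $y$ gives~\eqref{eq:insertion_entropy}.
\end{proof}

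\subsection{Moving a particle}

To stay in the canonical ensemble, we remove one particle and insert it again elsewhere. The particle to be removed is chosen with a weight, as in the method of Benguria and Lieb~\cite{Lieb-84}.

\begin{proposition}[Cost of moving one particle]\label{prop:move}
Let $\omega$ be allowed for $\alpha$, let $w>0$ be a bounded Lipschitz function on $\R^3$, and let $0\leq G\leq1$ be a symmetric Lipschitz function of the positions. Put $\xi_j=\sqrt{w_j}\,G$. Then, for every $s\geq0$,
\begin{multline}
\sum_{j\in\alpha}\av{\xi_j\big(\cE_j-e_\alpha\Phi[\omega]\big)\xi_j}\leq C\sum_{j\in\alpha}\av{\xi_j^2\big(s+\Theta[\omega]\big)+|\nabla\xi_j|^2}\\
+Ce^{-s}\left(\int_\Omega w+\av{\cN_w}\right),
\label{eq:move}
\end{multline}
where $\nabla$ is the gradient in all the positions. In addition,
\begin{align}
F(\bN+\bo_\alpha)-F(\bN)&\leq\av{e_\alpha\Phi[\omega]+C\Theta[\omega]},\label{eq:add}\\
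F(\bN-\bo_\alpha)-F(\bN)&\leq-\frac1{N_\alpha}\sum_{j\in\alpha}\av{\cE_j}+C.\label{eq:remove}
\end{align}
\end{proposition}

\begin{proof}
Let $R_p$ annihilate a particle of species $\alpha$ in the orbital
$$(2\pi)^{-3/2}\,\1_{\Omega_{k(\alpha)}}(x)\sqrt{w(x)}\,e^{ip\cdot x}$$
with a given spin. The sum over this spin is included in $\int dp$. If $O$ is an operator on $\gH_{\bN-\bo_\alpha}$ and $O^{(j)}$ is its action on the particles other than $j$, Plancherel's theorem gives
\begin{equation}
\begin{gathered}
\int R_p^*\,O\,R_p\,dp=\sum_{j\in\alpha}\sqrt{w_j}\,O^{(j)}\sqrt{w_j},\\
\int|p|^2R_p^*R_p\,dp=\sum_{j\in\alpha}\sqrt{w_j}\,(-\Delta_j)\sqrt{w_j}.
\end{gathered}
\label{eq:Plancherel}
\end{equation}
We choose $\tau=1/(4A\max_\alpha m_\alpha)$, so that $T\tau\leq1/(4m_j)$. The canonical (anti)commutation relations imply
\begin{equation}
\int e^{-\tau|p|^2}R_pR_p^*\,dp\leq C\int_\Omega w+\cN_w.
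\label{eq:RR}
\end{equation}

We apply Lemma~\ref{lem:EEB} with $\bN'=\bN$, the measure $d\mu\,dp$, and
$$B_{y,r,p}=I_{y,r}R_pG,\qquad\lambda_{y,r,p}=\tau|p|^2+s.$$
By $G^2\leq1$, \eqref{eq:RR} and~\eqref{eq:insertion_entropy}, the right side of the lemma is at least
$$-Te^{-s}\left(C\int_\Omega w+\av{\cN_w}\right).$$
To bound the left side we use~\eqref{eq:insertion_energy} and then~\eqref{eq:Plancherel}. We have
$$H^{(j)}=H+\frac{\Delta_j}{2m_j}-e_j\Phi_j.$$
Deleting a particle of species $\alpha$ decreases both $e_\alpha\Phi[\omega]$ and $\Theta[\omega]$. Since $T\tau\leq1/(4m_j)$, the left side is at most
$$\sum_np_n\sum_{j\in\alpha}\av{\xi_j\Psi_n,\big(H-E_n-\cE_j+e_\alpha\Phi[\omega]+C\Theta[\omega]+Ts\big)\xi_j\Psi_n}.$$
Inserting~\eqref{eq:multiplier} gives~\eqref{eq:move}.

For~\eqref{eq:add} we apply Lemma~\ref{lem:EEB} to $I_{y,r}$ with $\lambda=0$, and use Lemma~\ref{lem:insertion} with $b=1$. The resulting term $T$ is bounded by $A\Theta[\omega]$. For~\eqref{eq:remove} we apply it to $R_p$ with $w=1$ and $\lambda=\tau|p|^2$. By~\eqref{eq:Plancherel} and~\eqref{eq:RR}, this gives
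$$N_\alpha\big(F(\bN)-F(\bN-\bo_\alpha)\big)-\sum_{j\in\alpha}\av{\cE_j}\geq-CL^3,$$
and it remains to divide by $N_\alpha\geq L^3/A$.
\end{proof}

\section{Proof of Theorems~\ref{thm:energy} and~\ref{thm:potential}}\label{sec:proof}

We measure the voltage of each body by averaging $\Phi$ over a macroscopic ball inside it. Section~\ref{sec:global} shows that this average $P_k$ gives the cost of adding or removing a particle. The main task is then to prove that $P_k$ is close to $V_k$, that is, that the potential does not drop by much across the surface.

In Section~\ref{sec:subtract} we subtract from $\Phi$ the classical potential with the voltages $P_k$. In Section~\ref{sec:inside} we bound the difference inside the bodies in terms of the local energy, by moving a particle from the bulk to the point of interest. In Section~\ref{sec:local} we bound the local energy in terms of the potential, by moving particles in the opposite direction. Nothing can be inserted outside the containers, and this is why we use the weight of Section~\ref{sec:weight}, which is superharmonic there. The theorems are deduced in Sections~\ref{sec:proof_potential} and~\ref{sec:proof_energy}.

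Throughout the section we use the notation
$$\Sigma:=1+\frac{|Q|^2}{L^4},\qquad\eps:=L^{-\gamma}.$$

\subsection{The potential in the bulk}\label{sec:global}

Fix a closed ball in each $D_k$, and let $\nu_k$ be the uniform probability density on its dilation by $L$. We define
\begin{equation}
\boxed{P_k:=\Phi[\nu_k].}
\end{equation}
The vector $P=(P_k)$ is a bounded function of the positions. Since $\delta(y)^{-2}\leq1+\sum_j|y-x_j|^{-2}\1(|y-x_j|<1)$, we have for all configurations
\begin{equation}
\Theta[\nu_k]\leq1+CNL^{-3}\leq C.
\label{eq:Theta_bulk}
\end{equation}

\begin{lemma}[Chemical potentials]\label{lem:global}
On $\gH_\bN$ we have
\begin{equation}
\sum_j\big(\cE_j-e_jP_{k(j)}\big)\geq-CL^3\Sigma.
\label{eq:global}
\end{equation}
Moreover, for every species $\alpha$ and both signs,
\begin{equation}
F(\bN\pm\bo_\alpha)-F(\bN)\leq\pm e_\alpha\av{P_{k(\alpha)}}+C\Sigma.
\label{eq:chemical}
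\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:stability} with $w=1$ gives
$$\sum_j\cE_j\geq\iint v(x-x')\,dq(x)\,dq(x')-CN.$$
Convolution with $v$ is the Fourier multiplier $4\pi|p|^{-2}(1+|p|^2)^{-1}$. By the Cauchy--Schwarz inequality,
$$P_k^2\leq\left(\iint\frac{\nu_k(x)\nu_k(x')}{|x-x'|}\,dx\,dx'+4\pi\int\nu_k^2\right)\iint v\,dq\,dq\leq\frac CL\iint v\,dq\,dq.$$
The left side of~\eqref{eq:global} is thus at least $cL|P|^2-Q\cdot P-CL^3$. Minimizing over $P$ proves~\eqref{eq:global}.

With the plus sign, \eqref{eq:chemical} follows from~\eqref{eq:add} and~\eqref{eq:Theta_bulk}. For the minus sign, we take $w=G=1$, $s=0$ and $\omega=\nu_{k(\alpha)}$ in~\eqref{eq:move}. We find that, for every species,
$$\sum_{j\in\alpha}\av{\cE_j-e_\alpha P_{k(\alpha)}}\leq CL^3.$$
By~\eqref{eq:global}, each of these finitely many sums is then also at least $-CL^3\Sigma$. We insert this lower bound in~\eqref{eq:remove}.
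\end{proof}

\subsection{Subtracting the classical potential}\label{sec:subtract}

We first regularize $h_k$. Let $\Lambda$ be the union of the closed unit cubes with centers in $\mathbb Z^3$ which lie at distance at most $3$ from $\Omega$. Let $\chi$ be a smooth radial probability density supported in $B(0,1)$.

\begin{lemma}[Regularized conductor potentials]\label{lem:h}
There are compactly supported signed measures $\mu_k$, of total variation at most $CL$, such that $\sigma_k=\mu_k\ast\chi$ and $\tilde h_k=\sigma_k\ast|x|^{-1}$ satisfy
\begin{equation}
\tilde h_k=\delta_{kl}\ \text{ on }\Omega_l,\qquad|\tilde h_k-h_k|\leq C\eps,\qquad|\sigma_k|\leq C\eps\1_\Lambda.
\label{eq:h}
\end{equation}
In addition,
\begin{equation}
\int\sigma_k\Phi=Q_k,\qquad\int\sigma_kh_l=\sC_{kl}.
\label{eq:Green}
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega_l^+=\{x:\dist(x,\Omega_l)\leq2\}$. These sets are unions of closed balls of radius $2$, so the Dirichlet problem in their complement is solvable. Let $h_k^+$ be the continuous function which equals $\delta_{kl}$ on $\Omega_l^+$, is harmonic elsewhere, and vanishes at infinity. By~\eqref{eq:Holder} and the maximum principle, $|h_k^+-h_k|\leq C\eps$ on $\R^3$.

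Since $0\leq h_k^+\leq1$, this function is superharmonic near $\Omega_k^+$ and subharmonic near the other $\Omega_l^+$. Hence $\mu_k=-\Delta h_k^+/4\pi$ has a constant sign on each $\Omega_l^+$. Testing it against a cut-off which varies on the scale $L$ and selects $\Omega_l^+$ shows that $|\mu_k|(\Omega_l^+)\leq CL$.

We have $\tilde h_k=h_k^+\ast\chi$, which equals $\delta_{kl}$ on $\Omega_l$. At distance larger than $3$ from $\Omega$, we have $\tilde h_k=h_k^+$ and $\sigma_k=0$. Within distance $4$ of $\Omega_l$, both $h_k$ and $h_k^+$ differ from $\delta_{kl}$ by at most $C\eps$. Writing $4\pi\sigma_k=-(h_k^+-\delta_{kl})\ast\Delta\chi$ near $\Omega_l$, we obtain~\eqref{eq:h}.

Finally, $\int\sigma_k\Phi=\int\tilde h_k\,dq=Q_k$. Since $\tilde h_k-h_k\in\dot H^1$ vanishes on $\Omega$, its gradient is orthogonal to $\nabla h_l$. Therefore $4\pi\int\sigma_kh_l=\int\nabla\tilde h_k\cdot\nabla h_l=4\pi\sC_{kl}$.
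\end{proof}

For each configuration we now define
\begin{equation}
\boxed{f:=Y\ast q,\qquad\psi:=v\ast q-\sum_kP_k\tilde h_k,\qquad\sigma:=\sum_kP_k\sigma_k.}
\end{equation}
These functions satisfy
\begin{equation}
(1-\Delta)f=4\pi q,\qquad-\Delta\psi=f-4\pi\sigma,\qquad\Phi=\psi+f+\sum_kP_k\tilde h_k.
\label{eq:equations}
\end{equation}
Let $t\geq0$ be the kinetic energy density of the Gibbs state, defined by $\av{\cT_w}=\int wt$. Our measure of the local energy is
$$\ed:=t+\av{|\nabla\psi|^2+f^2},\qquad M:=\sup_{x\in\R^3}\int_{B(x,1)}\ed.$$
For fixed $L$ and $\bN$, the function $\ed$ is integrable over $\R^3$, so $M$ is finite.

\begin{lemma}[Local number of particles]\label{lem:number}
For every $x\in\R^3$,
\begin{equation}
\av{n(x)^{5/3}}\leq C(1+M).
\label{eq:number}
\end{equation}
\end{lemma}

\begin{proof}
Let $n_-$ be the number of negative particles in $B(x,3)$. By~\eqref{eq:exclusion}, we have $\langle n_-^{5/3}\rangle\leq C(1+M)$. Let $0\leq\zeta\leq1$ be a smooth cut-off supported in $B(x,3)$ and equal to one on $B(x,2)$. Then $4\pi\int\zeta\,dq=\int f(1-\Delta)\zeta$. Hence the number of positive particles in $B(x,2)$ is at most $Cn_-+C\|f\|_{L^2(B(x,3))}$, and~\eqref{eq:number} follows.
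\end{proof}

\subsection{The potential inside the bodies}\label{sec:inside}

If the potential near a point were much larger than $P_k$, we could lower the energy by bringing a negative particle there. If it were much smaller, we could bring a positive one. The next result makes this quantitative.

\begin{proposition}[Local potential in terms of the local energy]\label{prop:inside}
Assume that $B(y,2)\subset\Omega_k$. Let $\omega_y$ be the uniform probability density on $B(y,1)$, and put $Z_y=\Phi[\omega_y]-P_k$. Then
\begin{equation}
\av{Z_y^2}\leq C\big(\Sigma^2+M^{4/5}\big).
\label{eq:inside}
\end{equation}
\end{proposition}

\begin{proof}
We write $Z=Z_y$ and $\Theta=\Theta[\omega_y]$. The function $Z$ is bounded, symmetric and Lipschitz. Choose a sign $\pm$, and a species $\alpha$ in the $k$th body with $\pm e_\alpha<0$. For $\ell\geq1$ put $G=\theta(\pm Z/\ell)$. On the support of $G$ we have $-e_\alpha Z=|e_\alpha||Z|$.

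We apply~\eqref{eq:move} with $w=1$, $s=\sqrt\ell$ and this $G$ to every species. For $\alpha$ we take $\omega=\omega_y$, and for each other species $\alpha'$ we take $\omega=\nu_{k(\alpha')}$. Adding the inequalities and using~\eqref{eq:Theta_bulk}, we obtain
\begin{multline*}
\Big\langle G\sum_j\big(\cE_j-e_jP_{k(j)}\big)G\Big\rangle+N_\alpha|e_\alpha|\av{G^2|Z|}\\
\leq CL^3\left(\av{G^2(\sqrt\ell+\Theta)+|\nabla G|^2}+e^{-\sqrt\ell}\right).
\end{multline*}
By~\eqref{eq:global}, the first term is at least $-CL^3\Sigma\av{G^2}$. Since $N_\alpha\geq L^3/A$, and $\ell\leq8|Z|$ on the support of $G$, we conclude that
\begin{equation}
\av{G^2|Z|}\leq C\av{G^2\big(\Sigma+\Theta+|Z|^{1/2}\big)}+C\av{|\nabla G|^2}+Ce^{-\sqrt\ell}.
\label{eq:level}
\end{equation}

We integrate this over $\ell\geq1$ and add the two signs. With $c_\theta=\int\theta(r)^2r^{-2}\,dr$, we have
$$\sum_\pm\int_1^\infty G^2\,d\ell\leq c_\theta|Z|,$$
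with equality when $|Z|\geq1$. Also $\int_1^\infty|\nabla G|^2\,d\ell\leq C|\nabla Z|^2$. Thus
$$\av{Z^2}\leq C+C\av{|Z|\big(\Sigma+\Theta+|Z|^{1/2}\big)}+C\av{|\nabla Z|^2},$$
and Young's inequality gives
\begin{equation}
\av{Z^2}\leq C\Sigma^2+C\av{\Theta^2}+C\av{|\nabla Z|^2}.
\label{eq:Z}
\end{equation}

It remains to bound the last two terms. For $0<r\leq1$, we distinguish the points where $\delta\geq r$ from those where $\delta<r$, and find $\Theta\leq r^{-2}+C\,n(y)\,r$. The choice $r=(1+n(y))^{-1/3}$ gives $\Theta\leq C(1+n(y))^{2/3}$. By Newton's theorem,
$$|\nabla Z|^2\leq C\sum_j\frac1{(1+|x_j-y|)^4}+\frac{CN}{L^4}.$$
Lemma~\ref{lem:number} and H\"older's inequality therefore imply
$$\av{\Theta^2}\leq C(1+M)^{4/5},\qquad\av{|\nabla Z|^2}\leq C(1+M)^{3/5}.$$
Inserting these bounds in~\eqref{eq:Z} proves~\eqref{eq:inside}.
\end{proof}

\subsection{A weight adapted to the bodies}\label{sec:weight}

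Let $x_0\in\R^3$ and let $0<\kappa<1$ be a small parameter. Until $\kappa$ is fixed in Section~\ref{sec:local}, all constants are independent of $\kappa$. They never depend on $x_0$. We define $w\in\dot H^1(\R^3)$ by
\begin{equation}
\boxed{-\Delta w+\kappa^2\1_\Lambda w=\phi,\qquad\phi:=\kappa^2\1_{B(x_0,1/\kappa)}.}
\label{eq:def_w}
\end{equation}

\begin{lemma}[Properties of the weight]\label{lem:w}
The function $w$ is positive and $C^1$, with $w=O(|x|^{-1})$ and $\nabla w=O(|x|^{-2})$ at infinity. It satisfies $w\leq C$ on $\R^3$, $w\geq c$ on $B(x_0,1/\kappa)$, and
\begin{equation}
|\Delta w|\leq C\kappa^2w,\qquad|\nabla w|\leq C\kappa w,\qquad\int_\Lambda w\leq C\kappa^{-3}.
\label{eq:w}
\end{equation}
\end{lemma}

\begin{proof}
The maximum principle gives $(-\Delta+\kappa^2)^{-1}\phi\leq w\leq(-\Delta)^{-1}\phi$. This implies the positivity and the upper and lower bounds. In particular $\phi\leq C\kappa^2w$, whence the first inequality in~\eqref{eq:w}. Thus $w$ solves $\Delta w=bw$ with $|b|\leq C\kappa^2$. Harnack's inequality and the interior gradient estimate~\cite{GilTru-01}, on balls of radius $1/\kappa$, give the second inequality.

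Finally, $4\pi w$ is the Coulomb potential of the bounded, compactly supported function $\phi-\kappa^2\1_\Lambda w$. This gives the regularity and the behavior at infinity. Since $w>0$, that function has a non-negative integral, which is the third inequality.
\end{proof}

The next proposition says that the Coulomb energy weighted by $w$ controls the local energy of the field. The negative term involving $\psi$ is small, and it lives only on $\Lambda$.

\begin{proposition}[Weighted Coulomb energy]\label{prop:weighted}
For $\kappa$ small enough,
\begin{multline}
\sum_jw_je_j\big(\Phi_j-P_{k(j)}\big)\geq\frac1{16\pi}\int\Big(w|\nabla\psi|^2+wf^2+\phi\psi^2\Big)-\frac18\cT_w-C\cN_w\\
-C\kappa^2\int_\Lambda w\psi^2-C\frac{\eps^2|P|^2}{\kappa^2}\int_\Lambda w.
\label{eq:weighted}
\end{multline}
\end{proposition}

\begin{proof}
On $\Omega_k$ we have $\psi=v\ast q-P_k$. The left side of~\eqref{eq:weighted} therefore equals
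\begin{equation}
\sum_{i\neq j}w_je_ie_jY(x_i-x_j)+\int w\psi\,dq-\sum_jw_je_j^2.
\label{eq:split}
\end{equation}
The last sum is at most $C\cN_w$.

\subsubsection*{Step 1. Short-range part}
Let $\eta=\sqrt w$, so that $|\nabla\eta|\leq C\kappa\eta$ and $|\Delta\eta|\leq C\kappa^2\eta$. The first term of~\eqref{eq:split} equals the left side of~\eqref{eq:stability} plus
$$X:=\frac12\iint\big(\eta(x)-\eta(x')\big)^2\,Y(x-x')\,dq(x)\,dq(x').$$
The kernel is continuous and vanishes on the diagonal. We claim that
\begin{equation}
X\geq-C\kappa^2\int wf^2.
\label{eq:commutator}
\end{equation}
Since $f\in L^2$, both sides are continuous under mollification of $q$, and we may assume $q$ smooth. Then
$$4\pi\eta q=(1-\Delta)(\eta f)+J,\qquad J=2\,{\rm div}(f\nabla\eta)-f\Delta\eta.$$
An integration by parts gives $\int\eta fJ=-\int|\nabla\eta|^2f^2$. Hence
\begin{align*}
4\pi X&=\av{4\pi\eta q,\eta f}_{L^2}-\av{4\pi\eta q,(1-\Delta)^{-1}4\pi\eta q}_{L^2}\\
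&=\int|\nabla\eta|^2f^2-\av{J,(1-\Delta)^{-1}J}_{L^2}.
\end{align*}
The last scalar product is at most $(2\|f\nabla\eta\|_{L^2}+\|f\Delta\eta\|_{L^2})^2$, which proves~\eqref{eq:commutator}. For small $\kappa$, Lemma~\ref{lem:stability} applies. The first term of~\eqref{eq:split} is thus at least
$$-\frac18\cT_w-C\cN_w-C\kappa^2\int wf^2.$$

\subsubsection*{Step 2. Long-range part}
We have $w\psi\in H^2(\R^3)$, so $4\pi\int w\psi\,dq=\int f(1-\Delta)(w\psi)$. We expand, use $-\Delta\psi=f-4\pi\sigma$, and integrate by parts. There are no terms at infinity, since $\psi=O(|x|^{-1})$ and $\nabla\psi=O(|x|^{-2})$. The result is
\begin{multline*}
4\pi\int w\psi\,dq=\int w\big(|\nabla\psi|^2+f^2\big)-2\int f\,\nabla w\cdot\nabla\psi\\
+\int\Big(\frac{\psi^2}2+f\psi\Big)\big(\phi-\kappa^2\1_\Lambda w\big)+4\pi\int w\sigma(\psi-f).
\end{multline*}
The second integral is bounded by $C\kappa\int w(|\nabla\psi|^2+f^2)$. In the third one we use $\phi\leq C\kappa^2w$ and
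$$\frac{\psi^2}4-f^2\leq\frac{\psi^2}2+f\psi\leq\psi^2+\frac{f^2}2.$$
For the fourth one, \eqref{eq:h} gives
$$4\pi|\sigma(\psi-f)|\leq\1_\Lambda\Big(\kappa^2(\psi^2+f^2)+C\kappa^{-2}\eps^2|P|^2\Big).$$
For small $\kappa$ we arrive at
\begin{multline*}
4\pi\int w\psi\,dq\geq\frac12\int w\big(|\nabla\psi|^2+f^2\big)+\frac14\int\phi\psi^2\\
-2\kappa^2\int_\Lambda w\psi^2-C\frac{\eps^2|P|^2}{\kappa^2}\int_\Lambda w.
\end{multline*}
Together with Step 1, this proves~\eqref{eq:weighted}, after decreasing $\kappa$ if necessary.
\end{proof}

\subsection{The local energy}\label{sec:local}

We now combine the two directions in which particles can be moved.

\begin{proposition}[Uniform local bound]\label{prop:local}
With $S:=\Sigma^2+\eps^2\av{|P|^2}$, we have
\begin{equation}
M+\sup_{x\in\R^3}\int_{B(x,1)}\av{\psi^2}\leq CS.
\label{eq:local}
\end{equation}
\end{proposition}

\begin{proof}
We apply~\eqref{eq:move} with the weight~\eqref{eq:def_w}, $G=1$, $s=0$ and $\omega=\nu_{k(\alpha)}$, and sum over the species. We use~\eqref{eq:Theta_bulk} and
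$$|\nabla_j(\sqrt{w_j}\,\Psi)|^2\geq\frac12w_j|\nabla_j\Psi|^2-Cw_j|\Psi|^2.$$
This gives
$$\frac14\av{\cT_w}+\Big\langle\sum_jw_je_j\big(\Phi_j-P_{k(j)}\big)\Big\rangle\leq C\av{\cN_w}+C\int_\Lambda w.$$
For small $\kappa$, the values of $w$ on any ball of fixed radius are comparable, uniformly in $\kappa$. Lemma~\ref{lem:number} then gives $\av{\cN_w}\leq C(1+M)^{3/5}\int_\Lambda w$. Inserting~\eqref{eq:weighted}, we obtain
\begin{equation}
\int w\,\ed+\int\phi\av{\psi^2}\leq C\kappa^2\int_\Lambda w\av{\psi^2}+C\big(\kappa^{-2}S+M^{3/5}\big)\int_\Lambda w.
\label{eq:Caccioppoli}
\end{equation}

Let $\square_z$ be one of the cubes of $\Lambda$, with center $z$. It is within distance $3$ of some $\Omega_k$. Since $D_k$ satisfies an interior cone condition, there is a point $y$ with $B(y,2)\subset\Omega_k$ and $|y-z|\leq C_0$, where $C_0$ depends only on the shapes. By~\eqref{eq:equations} and~\eqref{eq:h}, we have $Z_y=\int\omega_y(\psi+f)$. Poincar\'e's inequality in $B(z,C_0+1)$ therefore gives
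$$\int_{\square_z}\psi^2\leq CZ_y^2+C\int_{B(z,C_0+1)}\big(|\nabla\psi|^2+f^2\big).$$
We take expectations, use Proposition~\ref{prop:inside}, multiply by $w(z)$ and sum over the cubes. This yields
\begin{equation}
\int_\Lambda w\av{\psi^2}\leq C\int w\,\ed+C\big(\Sigma^2+M^{4/5}\big)\int_\Lambda w.
\label{eq:Poincare}
\end{equation}

The constants in~\eqref{eq:Caccioppoli} and~\eqref{eq:Poincare} do not depend on $\kappa$. We now fix $\kappa$ so small that the finite quantity $C\kappa^2\int w\,\ed$ can be absorbed in the left side of~\eqref{eq:Caccioppoli}. By Lemma~\ref{lem:w} we then have $\int_\Lambda w\leq C$, and $w,\phi\geq c$ on $B(x_0,1)$. Since $S\geq1$, we find
$$\int_{B(x_0,1)}\big(\ed+\av{\psi^2}\big)\leq C\big(S+M^{4/5}\big).$$
The supremum over $x_0$ gives $M\leq C(S+M^{4/5})$. As $M$ is finite, this implies $M\leq CS$, and~\eqref{eq:local} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:potential}}\label{sec:proof_potential}

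Let $h_P=\sum_kP_kh_k$. By~\eqref{eq:equations},
$$\Phi-h_P=\psi+f+\sum_kP_k(\tilde h_k-h_k).$$
Hence~\eqref{eq:h} and~\eqref{eq:local} give
\begin{equation}
\sup_{x\in\R^3}\av{\int_{B(x,1)}|\Phi-h_P|^2}\leq CS.
\label{eq:Phi_P}
\end{equation}
It remains to identify $P$. By~\eqref{eq:Green},
$$Q_k-(\sC P)_k=\int\sigma_k(\Phi-h_P)=\int\chi\ast(\Phi-h_P)\,d\mu_k.$$
At every point, $\chi\ast(\Phi-h_P)$ has a second moment at most $CS$, by~\eqref{eq:Phi_P}. The measure $\mu_k$ has total variation at most $CL$. Minkowski's inequality gives $\av{|Q-\sC P|^2}\leq CL^2S$. Since $\|\sC^{-1}\|\leq C/L$, we deduce that
$$\av{|P-V|^2}\leq CS\leq C\Sigma^2+C\eps^2|V|^2+C\eps^2\av{|P-V|^2}.$$
For large $L$ the last term can be absorbed in the left side. We have $\Sigma+\eps|V|\leq C\cR(Q)$, and therefore
\begin{equation}
\av{|P-V|^2}+S\leq C\,\cR(Q)^2.
\label{eq:P_V}
\end{equation}
Now $|h_P-h_V|\leq C|P-V|$, so the first bound in~\eqref{eq:potential} follows from~\eqref{eq:Phi_P} and~\eqref{eq:P_V}. The second follows from~\eqref{eq:number}, \eqref{eq:local} and~\eqref{eq:P_V}.\qed

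\subsection{Proof of Theorem~\ref{thm:energy} and Corollary~\ref{cor:force}}\label{sec:proof_energy}

Inserting~\eqref{eq:P_V} in~\eqref{eq:chemical}, we obtain
\begin{equation}
F(\bN\pm\bo_\alpha)-F(\bN)\leq\pm e_\alpha V_{k(\alpha)}+C\,\cR(Q).
\label{eq:two_signs}
\end{equation}
The plus sign is one half of~\eqref{eq:one_step}. For the other half we use the minus sign at $\bN+\bo_\alpha$, which is admissible with $2A$ in place of $A$. Adding one particle changes $V$ by $O(1/L)$, and $\cR(Q)$ by at most a constant factor. This proves~\eqref{eq:one_step}.

Adding a particle of species $\alpha$ changes $W$ by $e_\alpha V_{k(\alpha)}+O(1/L)$. Thus $F-W$ changes by at most $C\cR(Q)$. We join $\bN'$ to $\bN$ by a lattice path which is monotone in each coordinate and stays within a bounded distance of the straight segment. It has at most $C|\bN-\bN'|$ steps. All its points are admissible, and their charges are bounded by $\max(|Q|,|Q'|)+C$. Summing along the path gives~\eqref{eq:Lipschitz}, and Theorem~\ref{thm:energy} is proved.

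For the corollary it suffices, by~\eqref{eq:Lipschitz}, to treat $\bN=\bN^0$. Let $U$ be the Coulomb interaction between different bodies, which is a bounded function. Let $\av{\,\cdot\,}_0$ be the Gibbs state of $H-U$, that is, the product of the Gibbs states of the separate bodies. By the concavity of the free energy in the Hamiltonian,
$$\av{U}\leq F(\bN^0)-\sum_kF_k(\bN^0)\leq\av{U}_0.$$
Choose cut-offs $\zeta_k$ which vary on the scale $L$, equal one on $\Omega_k$, and have supports in $B(0,CL)$ at mutual distances at least $cL$. Since $-\Delta\Phi=4\pi q$,
$$U=\frac1{16\pi^2}\sum_{k<l}\iint\Phi(x)\Phi(x')\,\Delta_x\Delta_{x'}\left(\frac{\zeta_k(x)\zeta_l(x')}{|x-x'|}\right)dx\,dx'.$$
The kernel is $O(L^{-5})$, so
$$|U|\leq\frac C{L^2}\int_{B(0,CL)}\Phi^2.$$
Theorem~\ref{thm:potential} with $Q=0$ gives $\av{|U|}\leq CL$. The potential $\Phi$ is the sum of the potentials of the $K$ bodies, so the same theorem applied to each body alone gives $\av{|U|}_0\leq CL$. This proves~\eqref{eq:force}.\qed

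\end{document}
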